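\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lem}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{notation}[proposition]{Notation}
\theoremstyle{remark}
\newtheorem{example}[proposition]{Example}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\dF}{\mathbb F}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\rH}{\mathrm H}
\newcommand{\rE}{\mathrm E}
\newcommand{\Bun}{\mathrm{Bun}_G}
\newcommand{\Nilp}{\mathrm{Nilp}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Dbc}{\cD^{\mathrm b}_{\mathrm c}}
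\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\LT}{LT}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Shv}{Shv}
\DeclareMathOperator{\Funct}{Funct}

\begin{document}

\title[A canonical basis of automorphic functions]
{The trace of Frobenius and a canonical basis of automorphic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $G$ be a split reductive group over a finite field of sufficiently large characteristic. We prove that the Frobenius-invariant irreducible perverse sheaves with nilpotent singular support on the stack of $G$-bundles on a curve give a basis of the space of unramified automorphic functions, and that this basis is independent of $\ell$. This is the global analogue of Lusztig's basis theorem for character sheaves. The main step is a general result on the categorical trace of Frobenius on constructible complexes: it vanishes in negative degrees, and in degree zero it is freely generated by the invariant simple perverse sheaves.
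\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

In \cite{Lus}, Lusztig showed that the trace functions of the Frobenius-invariant character sheaves on a reductive group form a basis of the space of class functions. In characteristic zero, character sheaves are characterized by the nilpotence of their singular support \cite{MV,Gin}. Laumon \cite{Lau1,Lau2} introduced a global nilpotent cone in the cotangent bundle of the moduli stack of bundles on a curve, and proposed that automorphic sheaves satisfy the corresponding condition. This analogy leads to a basic question: do the Frobenius-invariant irreducible perverse sheaves with nilpotent singular support give a basis of the space of automorphic functions? In this article, we show that they do.

The answer is classical for tori, by class field theory, and for the projective line. For $\mathrm{GL}_r$ and an elliptic curve, Schiffmann \cite{Sch} obtained a canonical basis of the spherical Hall algebra from constituents of Eisenstein sheaves. We know of no earlier proof, for a general group and curve, of either the spanning property or the linear independence.

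The closest earlier result is the theorem of Arinkin, Gaitsgory, Kazhdan, Raskin, Rozenblyum and Varshavsky \cite{AGK2}, complemented by \cite{GV,GR}. It identifies the space of compactly supported automorphic functions with the categorical trace of Frobenius on sheaves with nilpotent singular support, and our proof relies on it. That theorem does not by itself produce a basis, because a categorical trace is in general not spanned by classes of objects. We therefore compute the trace of Frobenius in degrees $\leq0$ for every category generated by simple perverse sheaves on a quotient stack. This includes the category of all constructible complexes on a variety.

\subsection{A canonical basis of automorphic functions}
\label{0ss:basis}

Let $\dF_q$ be a finite field of characteristic $p$ with algebraic closure $k$, and put $E=\Qbar_\ell$ for a prime $\ell\neq p$. Let $C$ be a smooth projective geometrically connected curve and $G$ a split connected reductive group, both over $\dF_q$. We impose on $p$ the standing assumptions of \cite{AGK1,AGK2,GR} (see \cite[\S14.4.1]{AGK1}). They hold when $p$ is large in terms of the root datum of $G$.

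Let $\Bun$ be the stack of $G$-bundles on $C$, viewed over $k$, and let $F$ be its Frobenius endomorphism. Denote by $\Irr$ the set of isomorphism classes of irreducible perverse $E$-sheaves on $\Bun$ whose singular support lies in the global nilpotent cone $\Nilp\subseteq T^*\Bun$. Denote by $\Irr^F$ the subset fixed by $F$. For $P\in\Irr^F$, an isomorphism $F^*P\simeq P$ defines a trace function $f_P$ on $\Bun(\dF_q)$. It is well defined up to a nonzero scalar.

\begin{theorem}[\S\ref{3ss:basis} \& \S\ref{3ss:independence}]\label{0th:basis}
Under the above assumptions, the following hold.
\begin{enumerate}
  \item Every quasi-compact open substack of $\Bun$ meets the support of only finitely many $P\in\Irr^F$.

  \item Every function $\Bun(\dF_q)\to E$ is uniquely a possibly inf inite sum
  \[
  \sum_{P\in\Irr^F}c_Pf_P,\qquad c_P\in E.
  \]

  \item Fix an embedding $\Qbar\to E$. Each $f_P$ can be scaled to take values in $\Qbar$. The resulting set of lines of $\Qbar$-valued functions depends neither on $\ell$ nor on the embedding.
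\end{enumerate}
\end{theorem}

The sum in (2) is finite at each point by (1). The family dual to $(f_P)$ is thus a basis, in the usual sense, of the space of compactly supported automorphic functions. In \S\ref{3ss:basis}, we prove a finite form of the theorem on large quasi-compact open substacks, which gives an exact count of the sheaves. We treat only the everywhere unramified case.

\subsection{The trace of Frobenius on constructible complexes}
\label{0ss:trace}

Let $X$ be the base change to $k$ of the quotient stack of a separated $\dF_q$-scheme of finite type by a smooth connected affine group. Let $I$ be a Frobenius-stable set of isomorphism classes of simple perverse sheaves on $X$. Denote by $\cD_I(X)$ the stable $\infty$-category of bounded constructible complexes whose perverse constituents belong to $I$. The trace of Frobenius on its ind-completion is the twisted Hochschild complex $\HH(\cD_I(X),F_*)$. We call $P\in I$ \emph{periodic} if it is fixed by a positive power of $F$.

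\begin{theorem}[\S\ref{2ss:trace}]\label{0th:trace}
Put $T=\HH(\cD_I(X),F_*)$.
\begin{enumerate}
  \item We have $\rH^n(T)=0$ for $n<0$, and the classes of the elements of $I^F$ form a basis of $\rH^0(T)$.

  \item If every element of $I$ is periodic, then $\rH^n(T)=0$ for $n>0$.

  \item If $\Ext^1(P,F_*P)\neq0$ for some non-periodic $P\in I$, then $\rH^1(T)\neq0$.
\end{enumerate}
\end{theorem}

Part (2) applies, for instance, to sheaves of geometric origin. Part (3) applies to the category of all constructible complexes on the affine line (Example \ref{2ex:line}). It matters for Theorem \ref{0th:basis} that (1) has no periodicity hypothesis, since $\Irr$ usually contains non-periodic elements.

The proof runs as follows. In degree zero, a Hochschild cycle that does not come from objects is made of chains of classes in $\Ext^1$, and it is invariant under a rotation twisted by Frobenius. Invariance forces all sheaves in the chain to be periodic. They are then pure by Lafforgue's theorem, so the chain has nonzero weight and cannot be invariant. That an endofunctor acts trivially on its own trace is a familiar principle; see \cite{GKRV}. A similar use of weights to kill Hochschild homology appears in \cite{BCHN} for the affine Hecke category.

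Throughout, complexes are graded cohomologically. We fix an isomorphism $E\simeq\mathbb C$, to which all absolute values and weights refer. For Artin stacks, we use the $\infty$-categories of adic complexes, the six operations and the middle perverse t-structure as constructed in \cite{LO,LZ}. Singular supports are those of \cite{Bei,Bar}.

\section{Twisted Hochschild homology}
\label{1}

This chapter contains the algebraic part of the argument. In \S\ref{1ss:classes}, we recall twisted Hochschild complexes and classes of objects. In \S\ref{1ss:simple}, we study them for categories generated by simple objects.

\subsection{Traces and classes}
\label{1ss:classes}

Let $\cC$ be a small $E$-linear stable $\infty$-category, presented by a dg category. Let $\Phi$ be an exact $E$-linear endofunctor of $\cC$.

\begin{definition}
The \emph{twisted Hochschild complex} $\HH(\cC,\Phi)$ is the direct sum totalization of the simplicial object
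\begin{equation}\label{1eq:bar}
[j]\mapsto\bigoplus_{K_0,\dots,K_j}\RHom(K_0,K_1)\otimes\dots\otimes\RHom(K_{j-1},K_j)\otimes\RHom(K_j,\Phi K_0).
\end{equation}
The zeroth face applies $\Phi$ to the first morphism and composes the result with the last one. The other faces compose adjacent morphisms.
\end{definition}

This complex computes the categorical trace of $\Phi$ on $\mathrm{Ind}(\cC)$. It has the following standard properties; see \cite{Kel} and \cite[\S3]{GKRV}.
\begin{description}
  \item[(H1)] (Morita invariance) One obtains a quasi-isomorphic complex by letting the $K_i$ run through any set of objects that generates $\cC$ under shifts, cones and retracts.

  \item[(H2)] (Functoriality) An exact $E$-linear functor $f\colon\cC\to\cC'$, together with a natural transformation $f\Phi\to\Phi'f$, induces a map $\HH(\cC,\Phi)\to\HH(\cC',\Phi')$. These maps are compatible with composition.

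  \item[(H3)] (Classes) A pair $(K,\alpha\colon K\to\Phi K)$ defines a cycle in the term $j=0$ of \eqref{1eq:bar}. Its class $\cl(K,\alpha)\in\rH^0\HH(\cC,\Phi)$ is compatible with (H2). We have $\HH(\Perf(E),\mathrm{id})=E$, and in this case $\cl$ is the alternating trace $\tr$.
\end{description}

\begin{lem}\label{1le:additive}
The class $\cl$ is additive in fiber sequences of pairs. For an endomorphism $a$ of $V\in\Perf(E)$, we have $\cl(V\otimes K,a\otimes\alpha)=\tr(a)\cl(K,\alpha)$.
\end{lem}

\begin{proof}
A pair $(K,\alpha)$ gives a morphism $(\Perf(E),\mathrm{id})\to(\cC,\Phi)$ as in (H2), which proves the second assertion. In the same way, a morphism of pairs gives a morphism from the category of perfect modules over the quiver $\bullet\to\bullet$, equipped with the identity functor. The Hochschild homology of that category is $E^2$, and the two coordinates of a class are the traces at the two vertices. These are additive, so the first assertion follows.
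\end{proof}

\subsection{Categories generated by simple objects}
\label{1ss:simple}

In this section, we assume that $\Phi$ is an equivalence and that $\cC$ is generated by a family $(P_i)_{i\in I}$ with the following properties.
\begin{description}
  \item[(S1)] (Simplicity) The spaces $A^n(i,i')=\Ext^n(P_i,P_{i'})$ are finite-dimensional and vanish for $n<0$. We have $A^0(i,i)=E$, and $A^0(i,i')=0$ for $i\neq i'$.

  \item[(S2)] (Stability) We are given a permutation $\phi$ of $I$ and isomorphisms $u_i\colon\Phi P_i\to P_{\phi(i)}$. We also write $\phi$ for the map
  \[
  A^n(i,i')\to A^n(\phi(i),\phi(i')),\qquad a\mapsto u_{i'}\circ\Phi(a)\circ u_i^{-1}.
  \]

  \item[(S3)] (Contraction) Let $N\geq1$ and $n\geq1$. If $\phi^N$ fixes $i$ and $i'$, then all eigenvalues of $\phi^N$ on $A^n(i,i')$ have absolute value $<1$.
\end{description}

\begin{proposition}\label{1pr:trace}
Put $T=\HH(\cC,\Phi)$.
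\begin{enumerate}
  \item We have $\rH^n(T)=0$ for $n<0$. The classes $\cl(P_i,u_i^{-1})$ with $\phi(i)=i$ form a basis of $\rH^0(T)$.

  \item If all orbits of $\phi$ on $I$ are finite, then $\rH^n(T)=0$ for $n>0$.

  \item If $A^1(i,\phi(i))\neq0$ for some $i$ with infinite orbit, then $\rH^1(T)\neq0$.
\end{enumerate}
\end{proposition}

The proof uses the following spaces of chains.

\begin{notation}
Put $A=\bigoplus_{n\geq0}A^n$ and $A^+=\bigoplus_{n\geq1}A^n$. For $j\geq1$, put
\[
W_j=\bigoplus_{\substack{i_0,\dots,i_j\in I\\ i_j=\phi(i_0)}}A^+(i_0,i_1)\otimes\dots\otimes A^+(i_{j-1},i_j).
\]
The grading of $A$ induces the \emph{internal degree} on $W_j$, which is at least $j$. Applying $\phi$ to every factor gives a graded automorphism $\phi$ of $W_j$. Let $W_0$ be the vector space with basis $I^\phi$, placed in internal degree $0$.
\end{notation}

\begin{lem}\label{1le:injective}
For $j\geq1$, the endomorphism $1-\phi^2$ of $W_j$ is injective. It is bijective if all orbits of $\phi$ on $I$ are finite.
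\end{lem}

\begin{proof}
We fix an internal degree and decompose $W_j$ according to the orbits of $\phi$ on tuples $(i_0,\dots,i_j)$. The support of an element is a finite set of tuples. A nonempty finite subset of an infinite orbit is not stable under $\phi^2$. Hence $1-\phi^2$ is injective on the summand attached to an infinite orbit.

The summand attached to a finite orbit is finite-dimensional. Choose an even integer $N\geq2$ such that $\phi^N$ fixes all tuples in the orbit. Every eigenvalue of $\phi^N$ on the summand is a product of $j$ numbers of absolute value $<1$, by (S3). Thus $1-\phi^N$ is invertible on the summand, and so is its divisor $1-\phi^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{1pr:trace}]
By (H1), we may form \eqref{1eq:bar} with the objects $P_i$. The filtration by $j$ is increasing, exhaustive and bounded below. It gives a convergent spectral sequence
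\[
\rE^2_{j,n}\Rightarrow\rH^{n-j}(T),\qquad d^r\colon\rE^r_{j,n}\to\rE^r_{j-r,n-r+1}.
\]
By the K\"unneth formula and (S2), $\rE^2_{j,n}$ is the part of internal degree $n$ of the $j$-th Hochschild homology of the graded category $A$, twisted by $\phi$. By (S1), the normalized complex computing this homology has terms
\[
B_j=\bigoplus_{i_0,\dots,i_j}A^+(i_0,i_1)\otimes\dots\otimes A^+(i_{j-1},i_j)\otimes A(i_j,\phi(i_0)).
\]
Writing compositions from left to right, its differential is
\begin{multline*}
b(a_1\otimes\dots\otimes a_j\otimes m)=\pm\, a_2\otimes\dots\otimes a_j\otimes m\phi(a_1)\\
+\sum_{s=1}^{j-1}\pm\, a_1\otimes\dots\otimes a_sa_{s+1}\otimes\dots\otimes a_j\otimes m\ \pm\ a_1\otimes\dots\otimes a_{j-1}\otimes a_jm,
\end{multline*}
where the signs depend only on the positions and the degrees of the factors.

Decomposing the last factor as $A^0\oplus A^+$, we obtain
\[
B_j=W_j\oplus W_{j+1}.
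\]
We filter $B$ by the index of $W$, that is, by the number of factors of positive degree. The only terms of $b$ that do not lower this number are the first and the last one, in the case where $m$ has degree $0$. For $j\geq1$, they map $W_j\subseteq B_j$ to $W_j\subseteq B_{j-1}$. Up to a sign, their sum is $1-t$, where
\[
t(a_1\otimes\dots\otimes a_j)=\pm\, a_2\otimes\dots\otimes a_j\otimes\phi(a_1).
\]
On a tensor product of homogeneous elements, $t^j$ acts as $\pm\phi$, with a sign that depends only on their degrees. Therefore $t^{2j}=\phi^2$. Since $1-t$ divides $1-t^{2j}$, Lemma \ref{1le:injective} shows that $1-t$ is injective on $W_j$, and that it is bijective if all orbits are finite.

For (1), note that $B_j$ is concentrated in internal degrees $\geq j$. Thus $\rE^2_{j,n}=0$ for $n<j$, which proves the vanishing in negative degrees. Let $j\geq1$ and let $w\in B_j$ be a cycle of internal degree $j$. Then $w$ lies in $W_j$, because $W_{j+1}$ has internal degrees $\geq j+1$. The component of $bw$ in $W_j$ is $\pm(1-t)w$, so $w=0$. It follows that
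\begin{equation}\label{1eq:diagonal}
\rE^2_{j,j}=0\quad\text{for }j\geq1.
\end{equation}
The only remaining term of total degree $0$ is $\rE^2_{0,0}=W_0$. No nonzero differential leaves it, as $j=0$, and none enters it, as there are no terms of total degree $-1$. Hence $\rH^0(T)=W_0$. The basis vector $i\in I^\phi$ is represented by the cycle $u_i^{-1}\colon P_i\to\Phi P_i$.

For (2), fix $n\geq1$. The part of $B$ of internal degree $n$ has a finite filtration whose graded pieces are the internal degree $n$ parts of the complexes $W_j\xrightarrow{\pm(1-t)}W_j$, for $1\leq j\leq n$. These are acyclic, so $\rE^2_{j,n}=0$ for all $j$.

For (3), observe that $\rE^2_{0,1}$ is the cokernel of $1-t$ on $\bigoplus_iA^1(i,\phi(i))$, where $t=\pm\phi$. The contribution of the infinite orbit of $i$ is isomorphic to $A^1(i,\phi(i))$, hence is nonzero. No nonzero differential leaves this term, and none enters it by \eqref{1eq:diagonal}. Thus it injects into $\rH^1(T)$.
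\end{proof}

\section{The trace of Frobenius}
\label{2}

In this chapter, we apply Proposition \ref{1pr:trace} to perverse sheaves. In \S\ref{2ss:weights}, we check the contraction property using weights. In \S\ref{2ss:trace}, we prove Theorem \ref{0th:trace} and relate it to functions.

We fix a separated scheme $Y_0$ of finite type over $\dF_q$ with an action of a smooth connected affine group $H_0$, and put $X_0=[Y_0/H_0]$. We drop the subscript $0$ to denote base change to $k$, and write $\pi\colon Y\to X$ for the projection.

\subsection{Weights of extensions}
\label{2ss:weights}

The functor $F^*$ is a perverse t-exact autoequivalence of $\Dbc(X)$, with inverse $F_*$. A \emph{Weil structure over $\dF_{q^N}$} on a complex $K$ is an isomorphism $F^{N*}K\to K$, or equivalently an isomorphism $K\to F^N_*K$.

Since $\pi$ is smooth and surjective with connected fibers, the functor $\pi^\dagger=\pi^*[\dim H]$ is fully faithful on perverse sheaves and preserves simple objects \cite[4.2.5, 4.2.6.2]{BBD}.

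\begin{definition}
A Weil structure over $\dF_{q^N}$ on a perverse sheaf $P$ on $X$ is \emph{normalized} if $\pi^\dagger P$, with the induced Weil structure, comes from a perverse sheaf on $Y_0\otimes\dF_{q^N}$ that is pure of weight $0$.
\end{definition}

\begin{lem}\label{2le:normalize}
Every Weil structure on a simple perverse sheaf $P$ on $X$ has a normalized scalar multiple.
\end{lem}

\begin{proof}
We may assume $N=1$. The support of $\pi^\dagger P$ is irreducible and stable under Frobenius. Thus $\pi^\dagger P$ is the intermediate extension of $L[d]$, where $L$ is a geometrically irreducible lisse Weil sheaf on a smooth geometrically connected subscheme of $Y_0$ of dimension $d$. After scaling the Weil structure, $\det L$ has finite order and $L$ is an \'etale sheaf \cite[1.3.4, 1.3.14]{WeilII}. Then $L$ is pure of weight $0$ by \cite[VII.6, VII.7]{Laf} and \cite[1.6]{Del}. Its intermediate extension is pure of weight $d$ by \cite[5.3.2]{BBD}. We scale once more, by $q^{-d/2}$.
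\end{proof}

\begin{lem}\label{2le:weights}
Let $P$ and $Q$ be perverse sheaves on $X$. Then $\Ext^n(P,Q)$ is finite-dimensional for every $n$. If $P$ and $Q$ carry normalized Weil structures over $\dF_{q^N}$, then the eigenvalues of the geometric Frobenius on $\Ext^n(P,Q)$ have absolute value $\geq q^{Nn/2}$.
\end{lem}

\begin{proof}
Consider the direct image of $\mathrm R\mathcal{H}om(P,Q)$ under $X\to BH$. Its cohomology sheaves are constant, because $H$ is connected. By smooth base change along $\operatorname{Spec}k\to BH$, their stalks are the spaces $\Ext^b(\pi^\dagger P,\pi^\dagger Q)$. We obtain a first quadrant spectral sequence
\[
\rH^a(BH,E)\otimes\Ext^b(\pi^\dagger P,\pi^\dagger Q)\Rightarrow\Ext^{a+b}(P,Q),
\]
which is compatible with Frobenius. The first factor embeds in the cohomology of the classifying stack of a maximal torus, so it is finite-dimensional and pure of weight $a$. The second factor is finite-dimensional, and has weights $\geq b$ by \cite[5.1.15]{BBD}. The lemma follows.
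\end{proof}

\subsection{The trace and its local terms}
\label{2ss:trace}

\begin{proof}[Proof of Theorem \ref{0th:trace}]
Choose a representative $P_i$ of each $i\in I$, and let $\phi$ be the permutation of $I$ induced by $\Phi=F_*$. The $P_i$ generate $\cD_I(X)$. They satisfy (S1) by Schur's lemma and Lemma \ref{2le:weights}. By Proposition \ref{1pr:trace}, it remains to choose the $u_i$ so that (S3) holds.

On infinite orbits, we choose the $u_i$ arbitrarily. Suppose that $i$ has exact period $N$. Any choice of isomorphisms along its orbit gives an isomorphism
\[
v_i=u_{\phi^{N-1}(i)}\circ\Phi(u_{\phi^{N-2}(i)})\circ\dots\circ\Phi^{N-1}(u_i)\colon\Phi^NP_i\to P_i,
\]
and $v_i^{-1}$ is a Weil structure over $\dF_{q^N}$. By Lemma \ref{2le:normalize}, we can scale $u_i$ so that this structure is normalized. We have
\[
v_{\phi(i)}\circ\Phi^N(u_i)=u_i\circ\Phi(v_i).
\]
In other words, $u_i\colon F_*P_i\to P_{\phi(i)}$ respects the Weil structures. Since Frobenius preserves purity and weights, the Weil structures on all members of the orbit are normalized.

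Now let $N\geq1$ be any integer such that $\phi^N$ fixes $i$ and $i'$. The above Weil structures induce normalized ones over $\dF_{q^N}$. The automorphism $\phi^N$ of $\Ext^n(P_i,P_{i'})$ is induced by $F^N_*$, so it is the inverse of the geometric Frobenius, which is induced by $F^{N*}$. By Lemma \ref{2le:weights}, its eigenvalues have absolute value $\leq q^{-Nn/2}$. This proves (S3).
\end{proof}

Denote by $\Funct(X_0(\dF_q))$ the space of $E$-valued functions on the finite set of isomorphism classes of $X_0(\dF_q)$. For $x\in X_0(\dF_q)$, the stalk functor $x^*\colon\cD_I(X)\to\Perf(E)$ comes with an isomorphism $x^*F_*\simeq x^*$. By (H2), these functors define the \emph{local term map}
\[
\LT\colon\HH(\cD_I(X),F_*)\to\Funct(X_0(\dF_q)).
\]
By (H3), it sends $\cl(K,\alpha)$ to the usual trace function of $(K,\alpha)$.

\begin{corollary}\label{2co:image}
The image of $\rH^0(\LT)$ is spanned by the functions $f_P$ with $P\in I^F$. If all elements of $I$ are periodic, then $\LT$ is an equivalence if and only if these functions form a basis of $\Funct(X_0(\dF_q))$.
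\end{corollary}

\begin{proof}
This follows from Theorem \ref{0th:trace} (1) and (2).
\end{proof}

\begin{example}\label{2ex:line}
Let $X=\mathbb A^1$, and let $j\colon V\to X$ be the complement of $\{0,1\}$. Fix a generator of $\mathbb Z_\ell(1)$. For $c\in1+\ell\mathbb Z_\ell$, let $L_c$ be the pullback along $x(x-1)\colon V\to\mathbb G_m$ of the tame local system of rank one with monodromy $c$.

Suppose that $c$ is not a root of unity. Then $P_c=j_!L_c[1]\simeq j_*L_c[1]$ is a simple perverse sheaf. It is not periodic, since $F_*P_{c^q}\simeq P_c$. Moreover,
\[
\Ext^1(P_{c^q},P_c)=\rH^1(V,L_{c^{1-q}})
\]
has dimension $-\chi(V)=1$. By Theorem \ref{0th:trace} (3), the trace of Frobenius on $\Dbc(\mathbb A^1)$ is not concentrated in degree $0$.
\end{example}

\section{Sheaves with nilpotent singular support}
\label{3}

We now return to the setting of \S\ref{0ss:basis}. In \S\ref{3ss:input}, we state the results that we need from geometric Langlands theory. In \S\ref{3ss:basis}, we prove the basis theorem. The independence of $\ell$ is treated in \S\ref{3ss:independence}.

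\subsection{The trace theorem}
\label{3ss:input}

Let $\Shv(\Bun)$ be the category of ind-constructible $E$-sheaves on $\Bun$ in the sense of \cite[Appendix F]{AGK1}. Its compact objects form the thick subcategory generated by the objects $g_!K$, where $g\colon S\to\Bun$ is a morphism from a scheme of finite type and $K\in\Dbc(S)$. In particular, they are bounded and constructible, and their stalks vanish outside a quasi-compact open substack.

We say that a constructible complex is \emph{nilpotent} if its perverse cohomology sheaves have singular support in $\Nilp$. Nilpotent perverse sheaves form a Serre subcategory, which is stable under Frobenius. Denote by $\cN$ the full subcategory of $\Shv(\Bun)$ spanned by the nilpotent compact objects. We use the following results.
\begin{description}
  \item[(N1)] (Truncation, \cite[Theorem 14.1.5]{AGK1}) The stack $\Bun$ is a filtered union of quasi-compact open substacks $j\colon U\to\Bun$ such that $j_!j^*$ preserves nilpotent constructible complexes.

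  \item[(N2)] (Compact generation) The category $\Shv_{\Nilp}(\Bun)$ of \cite{AGK1} is generated by $\cN$, hence is equivalent to $\mathrm{Ind}(\cN)$. This is \cite[Conjecture 14.1.8]{AGK1}, proved in \cite{GR}.

  \item[(N3)] (Trace theorem) The local term map
  \[
  \LT\colon\HH(\cN,F_*)\to\Funct_{\mathrm c}(\Bun(\dF_q))
  \]
  to the space of finitely supported functions is an equivalence. Given (N2), this is proved in \cite{AGK2}. That the map used there is the one defined by stalks, as in \S\ref{2ss:trace}, is the theorem of \cite{GV}.
\end{description}

\begin{definition}
An open substack $j\colon U\to\Bun$ is \emph{admissible} if it is quasi-compact, it is defined over $\dF_q$, and $j_!j^*$ preserves nilpotent constructible complexes.
\end{definition}

\begin{lem}\label{3le:admissible}
Every quasi-compact open substack of $\Bun$ is contained in an admissible one. Every admissible open substack is a quotient stack as in \S\ref{2}, with $Y_0$ smooth.
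\end{lem}

\begin{proof}
A quasi-compact open substack has only finitely many Frobenius translates. So we may assume that the given substack is stable under Frobenius. It is then contained in some $U$ as in (N1), and in all translates of $U$. We have $j_!j^*K\simeq K\otimes j_!E$. Hence the property in (N1) is stable under finite intersections. It is also stable under Frobenius translation. The intersection of the translates of $U$ is therefore admissible.

For the second assertion, let $D\subseteq C$ be a sufficiently large effective divisor. Bundles in $U$ with a trivialization over $D$ are parametrized by a smooth quasi-projective scheme $Y_0$ \cite[Lemma 3.1]{Var}. We take $H_0$ to be the Weil restriction of $G$ from $D$ to $\dF_q$, which is smooth, connected and affine.
\end{proof}

\subsection{The basis theorem}
\label{3ss:basis}

In this section, we fix an admissible open substack $j\colon U\to\Bun$. We also fix a presentation $\pi\colon Y\to U=[Y/H]$ as in Lemma \ref{3le:admissible}.

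\begin{notation}
Put $I_U=\{P\in\Irr\mid j^*P\neq0\}$. For $P\in I_U$, the perverse sheaf $j^*P$ is simple and $P\simeq j_{!*}j^*P$. Thus $j^*$ identifies $I_U$ with a Frobenius-stable set of isomorphism classes of simple perverse sheaves on $U$. We write $\cD_U$ for $\cD_{I_U}(U)$.
\end{notation}

\begin{theorem}\label{3th:finite}
The set $I_U^F$ is finite. The restrictions to $U(\dF_q)$ of the functions $f_P$, for $P\in I_U^F$, form a basis of $\Funct(U(\dF_q))$.
\end{theorem}

Simple perverse sheaves on a stack are usually not compact, so Theorem \ref{0th:trace} does not apply to $\cN$ itself. The next two lemmas allow us to pass between $\cN$ and $\cD_U$.

\begin{lem}\label{3le:restrict}
The functor $j^*$ sends $\cN$ into $\cD_U$.
\end{lem}

\begin{proof}
Let $M$ be a nilpotent perverse sheaf on $\Bun$, and let $S$ be a simple quotient of a subobject $M'\subseteq j^*M$. It suffices to show that $j_{!*}S$ is a subquotient of $M$.

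Let $M''\subseteq M$ be the image of ${}^p\rH^0j_!M'\to M$, so that $j^*M''=M'$. By adjunction, the surjection $M'\to S$ gives a map $M''\to{}^p\rH^0j_*S$. Its image is the image of the composite
\[
{}^p\rH^0j_!M'\to{}^p\rH^0j_!S\to{}^p\rH^0j_*S.
\]
The first arrow is surjective, since ${}^p\rH^0j_!$ is right exact. So the image is $j_{!*}S$.
\end{proof}

\begin{lem}\label{3le:compact}
Put $h=\#H_0(\dF_q)$. Let $P\in I_U^F$, equipped with a Weil structure. Then there is an object $K_P$ of $\cN$ with a Weil structure such that
\begin{enumerate}
  \item the trace function of $K_P$ equals $hf_P$ on $U(\dF_q)$ and vanishes elsewhere; and

  \item $\cl(j^*K_P)=h\cl(j^*P)$ in $\rH^0\HH(\cD_U,F_*)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $g=j\circ\pi$ and $K_P=g_!g^*P$, with the induced Weil structure. Since $Y$ is a scheme of finite type, $K_P$ is compact. By the projection formula, we have
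\[
K_P\simeq j_!(\pi_!E\otimes j^*P).
\]
The morphism $\pi$ is a base change of $\operatorname{Spec}k\to BH$, and $H$ is connected. Hence $\mathrm R^a\pi_!E$ is the constant sheaf with value $\rH^a_{\mathrm c}(H,E)$, compatibly with Frobenius. The usual truncations of $\pi_!E$ thus give a finite filtration of $K_P$, compatible with the Weil structure, with graded pieces
\[
\rH^a_{\mathrm c}(H,E)[-a]\otimes j_!j^*P.
\]
These are nilpotent because $U$ is admissible. Therefore $K_P$ belongs to $\cN$.

By the Grothendieck trace formula, the alternating trace of Frobenius on $\rH^*_{\mathrm c}(H,E)$ is $h$. Both assertions now follow from the filtration and Lemma \ref{1le:additive}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{3th:finite}]
By Lemma \ref{3le:restrict} and (H2), we have a map
\[
j^*\colon\rH^0\HH(\cN,F_*)\to\rH^0\HH(\cD_U,F_*).
\]
For every $z$ in its source, $\LT(j^*z)$ is the restriction of $\LT(z)$ to $U(\dF_q)$.

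We first prove that the functions span. Let $f\in\Funct(U(\dF_q))$. By (N3), its extension by zero equals $\LT(z)$ for some $z$. Then $f=\LT(j^*z)$. By Corollary \ref{2co:image}, $f$ is a linear combination of the restrictions of the $f_P$ with $P\in I_U^F$.

Next, we prove linear independence. Suppose that a finite sum $\sum_{P\in I_U^F}c_Pf_P$ vanishes on $U(\dF_q)$. Put
\[
z=\sum_Pc_P\cl(K_P)\in\rH^0\HH(\cN,F_*).
\]
Then $\LT(z)=0$ by Lemma \ref{3le:compact} (1), so $z=0$ by (N3). By Lemma \ref{3le:compact} (2), we obtain
\[
0=j^*z=h\sum_Pc_P\cl(j^*P).
\]
The classes $\cl(j^*P)$ are linearly independent by Theorem \ref{0th:trace} (1). Hence all $c_P$ vanish.

Finally, $I_U^F$ is finite because $\Funct(U(\dF_q))$ is finite-dimensional.
\end{proof}

\begin{proof}[Proof of Theorem \ref{0th:basis} (1) and (2)]
Part (1) follows from Lemma \ref{3le:admissible} and Theorem \ref{3th:finite}.

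For (2), Theorem \ref{3th:finite} gives an isomorphism $E^{I_U^F}\to\Funct(U(\dF_q))$ for every admissible $U$. If $P\in\Irr^F$ does not belong to $I_U$, then $f_P$ vanishes on $U(\dF_q)$. So for $U\subseteq U'$, the isomorphisms intertwine the projection $E^{I_{U'}^F}\to E^{I_U^F}$ with restriction of functions. Passing to the limit over admissible $U$, we obtain an isomorphism from $\prod_{P\in\Irr^F}E$ onto the space of all functions on $\Bun(\dF_q)$.
\end{proof}

\begin{corollary}\label{3co:count}
Let $U$ be an admissible open substack.
\begin{enumerate}
  \item For every $n\geq1$, the number of elements of $I_U$ fixed by $F^n$ equals the number of isomorphism classes of $U(\dF_{q^n})$.

  \item Suppose $G=\mathrm{GL}_r$. Then there exists a Frobenius-equivariant bijection between the set of periodic elements of $I_U$ and the set of isomorphism classes of $U(k)$.
\end{enumerate}
\end{corollary}

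\begin{proof}
For (1), apply Theorem \ref{3th:finite} over $\dF_{q^n}$.

For (2), note that automorphism groups of vector bundles are connected. By Lang's theorem, the isomorphism classes of $U(\dF_{q^n})$ are exactly those of $U(k)$ that are fixed by $F^n$. Thus Frobenius has finite orbits on both sets, and each of its positive powers has the same finite number of fixed points on them. By M\"obius inversion, the two sets have the same number of orbits of each length.
\end{proof}

\subsection{Independence of $\ell$}
\label{3ss:independence}

Let $\ell'\neq p$ be a prime, possibly equal to $\ell$, and put $E'=\Qbar_{\ell'}$. Fix embeddings of $\Qbar$ into $E$ and $E'$. Consider two complexes on a stack over $\dF_q$, with coefficients in $E$ and $E'$ respectively. We say that they are \emph{compatible} if, over every finite extension of $\dF_q$, their trace functions take values in $\Qbar$ and agree.

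\begin{lem}\label{3le:support}
Compatible perverse sheaves $Q$ and $Q'$ on a smooth scheme $Y_0$ of finite type over $\dF_q$ have the same singular support.
\end{lem}

\begin{proof}
Let $Z\to Y$ be a morphism from a separated $k$-scheme of finite type. It is defined over a finite field, over which the pullbacks of $Q$ and $Q'$ have the same $L$-function. Comparing degrees gives $\chi_{\mathrm c}(Z,Q)=\chi_{\mathrm c}(Z,Q')$.

Choose torsion-free perverse integral models of $Q$ and $Q'$, and let $\bar Q$ and $\bar Q'$ be their reductions. These are perverse sheaves with coefficients in finite fields. Reduction does not change the above Euler characteristics, and it does not change the singular support \cite{Bar}. Two complexes that have the same Euler characteristics on all $Z\to Y$ have the same characteristic cycle \cite[\S3]{SY}. Finally, the singular support of a perverse sheaf is the support of its characteristic cycle \cite[Proposition 5.14]{Sai}. The lemma follows.
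\end{proof}

\begin{proof}[Proof of Theorem \ref{0th:basis} (3)]
Let $P\in\Irr^F$. It is the intermediate extension of $L[\dim V_0]$, where $V_0$ is a smooth, geometrically irreducible, quasi-compact, locally closed substack defined over $\dF_q$, and $L$ is a geometrically irreducible lisse Weil sheaf on $V_0$. We scale the Weil structure so that $\det L$ has finite order.

By the companion theorem of Lafforgue and Drinfeld \cite{Laf,Dri}, extended to smooth Artin stacks in \cite{Zhe}, there is a lisse $E'$-sheaf $L'$ on $V_0$ compatible with $L$. Companions preserve irreducibility over every finite extension of $\dF_q$, so $L'$ is geometrically irreducible. Let $P'$ be the intermediate extension of $L'[\dim V_0]$. It is an irreducible Frobenius-invariant perverse sheaf on $\Bun$.

Let $U$ be an admissible open substack containing $V$, with presentation $\pi\colon Y\to U$. Intermediate extension commutes with smooth pullback, and on schemes it preserves compatibility of pure sheaves by Gabber's theorem \cite{Fuj}. Thus $\pi^\dagger P$ and $\pi^\dagger P'$ are compatible, and they have the same singular support by Lemma \ref{3le:support}. Every point of $U(\dF_q)$ lifts to $Y_0(\dF_q)$ by Lang's theorem. As $U$ can be taken arbitrarily large, we conclude that $P'$ is nilpotent and that $f_P=f_{P'}$ takes values in $\Qbar$.

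Therefore every line of the basis attached to $\Qbar\to E$ is a line of the basis attached to $\Qbar\to E'$. The opposite inclusion follows by symmetry.
\end{proof}

\end{document}
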